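\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sm}{\mathsf{m}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Thermalization by Coulomb collisions]{Thermalization by Coulomb collisions and the Euler limit of Langevin dynamics with vanishing friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Langevin dynamics of $N$ point charges in three dimensions with the exact Coulomb repulsion, when the friction is smaller than the collision frequency by a power of $N$. We prove that the local velocity distribution becomes Maxwellian, on time scales over which the heat bath changes a typical velocity by a vanishing amount. As a consequence, the incompressible Euler equation is derived at positive temperature. In the mean field scaling, collisions relax the anisotropy of the pressure in time $N^{1+a}$, for any small $a>0$. The proof uses the entropy dissipation to count incoming and outgoing collisions, and requires no molecular chaos assumption.
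\end{abstract}
\maketitle

\section{Introduction}
\subsection{Model description}
Consider $N$ point charges on the torus $\T^3=\R^3/\mathbf Z^3$, with a neutralizing background, evolving by
\begin{equation}\label{eq:LG}
dq_i=p_i\,dt,\qquad dp_i=-\nabla_{q_i}U\,dt-\gamma p_i\,dt+\sqrt{2\gamma/\beta}\,dW_i .
\end{equation}
The $W_i$ are independent Brownian motions, $\beta>0$ is fixed, and the friction $\gamma$ may depend on $N$. The Hamiltonian is
$$
H=\frac12\sum_i|p_i|^2+U,\qquad U=\frac{\lambda}{N}\sum_{i<j}g(q_i-q_j),
$$
where $-\Delta g=4\pi(\delta_0-1)$ and $\int g=0$. The kernel is not regularized. The choice $\lambda=1$ is the mean field scaling. In this scaling, and with a confining potential in place of the torus, Lu and Mattingly \cite{LM} proved geometric ergodicity for fixed $N$ and $\gamma$, and asked how the rate depends on $N$.

Two mechanisms can drive \eqref{eq:LG} to equilibrium. The bath acts at rate $\gamma$. Collisions, in which two particles come within distance $\lambda/N$ and are strongly deflected, should occur at rate $\lambda^2/N$ per particle. Their ratio is
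$$
\eps=\gamma N/\lambda^2 .
$$
The aim of this paper is to prove that the second mechanism works, in a regime where $\eps\to0$ and the first is negligible.

\subsection{Motivating and connected problems}
Kinetic theory predicts that a Coulomb gas thermalizes through its own collisions, as described by the Landau equation. Rigorous results for point charges have so far concerned regimes in which collisions have no leading order effect.

For $\lambda=1$ and fixed $\gamma$, the mean field limit is the Vlasov--Poisson--Fokker--Planck equation \cite{FW,Unif}. For $\gamma=0$, He and Lin \cite{HL} recently derived the Vlasov--Poisson equation on a short time interval. Uniform spectral gaps for the overdamped dynamics are proved in \cite{BM,GLNW}; there the relaxation comes from the bath. Collision operators have been obtained for regular potentials, as consistency statements or corrections \cite{BPS,DSR}, or for a tagged particle in a free gas \cite{BLB}.

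For $\lambda\to\infty$, Han-Kwan and Iacobelli \cite{HKI} and Rosenzweig \cite{Ros} derived the incompressible Euler equation from Newton's law, building on \cite{Bre,Ser}. Their data are monokinetic, that is, at zero temperature. At positive temperature a shear flow makes the pressure tensor anisotropic, and the Euler equation can hold only if collisions restore isotropy.

\subsection{Discussion on local equilibrium}
Olla, Varadhan and Yau \cite{OVY} derived Euler equations from a Hamiltonian dynamics with an added conservative noise. Each particle feels that noise at a rate which diverges on the macroscopic time scale, and the noise is what makes the velocities Maxwellian. Deng, Hani and Ma \cite{DHM} reach fluid equations from deterministic hard spheres by passing through the Boltzmann equation.

Here the only noise is the bath in \eqref{eq:LG}, and its total effect on a typical velocity may tend to zero. We use it in two ways. The entropy dissipation bounds the Fisher information of the $N$-particle law in the velocities. The noise also hides a colliding pair from distant particles. To our knowledge, the results below are the first in which Coulomb collisions are shown to thermalize such a system.

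Several tools are borrowed. The passage from local equilibrium to hydrodynamics is Yau's relative entropy method \cite{Yau}, combined with the modulated energy \cite{Ser} as in \cite{BJW}. Lemma \ref{lem:virial} uses a localized form of the corrector $\sum (p_i-p_j)\cdot(q_i-q_j)/|q_i-q_j|$ of \cite{LM}, which is a Morawetz functional. Smeared charges go back to Onsager, shrinking regions are familiar from infinite particle dynamics \cite{FD}, and \eqref{eq:trace} is a classical trace inequality of Kato type.

\subsection{Plan of the paper}
Section \ref{sec:main} states the results. Section \ref{sec:two} treats the two-body system and explains the strategy. Section \ref{sec:apriori} contains a priori estimates, and Section \ref{sec:count} counts collisions in the many-body system. The theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:ext} lists what remains open.

\section{Set-up and main results}\label{sec:main}
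As in \cite{LM}, using $H$ as a Lyapunov function shows that \eqref{eq:LG} has a unique global solution with distinct positions. Let $F_t$ be its law, $\pi\propto e^{-\beta H}$ the Gibbs measure, and $\Ent$ the relative entropy. We write
$$
\sm(v)=(\beta/2\pi)^{3/2}e^{-\beta|v|^2/2},\qquad \sA(v)=v\otimes v-\tfrac13|v|^2I .
$$
The statements involve three small positive absolute constants $\kappa_1,\kappa,a_0$, which are chosen in this order in the proof. The time horizon $T$ may depend on $N$.

\begin{assumption}\label{ass}
There are $a,C>0$ such that, for all large $N$:

(i) $1\le\lambda\le N^{11/20}$ and $N^{-a_0}\le\eps\le N^{-a}$;

(ii) $C^{-1}\eps^{\kappa}\le\gamma T\le C$;

(iii) $\int F_0\log F_0\le CN$ and $\E H(0)\le CN$.
\end{assumption}

Condition (ii) allows $\gamma T\to0$ at a polynomial rate. No independence is assumed in (iii). Fix a smooth probability density $\zeta$ supported in the unit ball of $\R^3$. With $\ell=\eps^{-\kappa_1}N^{-1/3}$, the local velocity distribution is
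$$
f_{t,x}=\frac1{N\ell^3}\sum_i\zeta\Big(\frac{q_i(t)-x}{\ell}\Big)\delta_{p_i(t)} .
$$

\begin{thm}[Local equilibrium]\label{thm:le}
Let Assumptions \ref{ass} hold, and choose $(t,x)$ uniformly in $[0,T]\times\T^3$, independently of the particles. Then every limit in law of $f_{t,x}$, for the vague topology, is almost surely a Maxwellian. Its mass, mean and temperature may be random, and zero mass or temperature is allowed. Its expected mass is one.
\end{thm}

\begin{thm}[Euler limit]\label{thm:euler}
Let $\lambda=N^{1/2+\alpha}$ and $\gamma=\gamma_0N^{-b}$, where $\gamma_0>0$, $0<\alpha\le a_0/4$ and $0\le b\le\kappa\alpha$. Let $\gamma_\infty=\lim\gamma$, so that $\gamma_\infty=0$ if $b>0$. Let $(u,P)$ be a smooth solution of
$$
\partial_tu+u\cdot\nabla u+\nabla P=-\gamma_\infty u,\qquad \nabla\cdot u=0
$$
on $[0,T]\times\T^3$, with $T$ fixed, and put $\psi_t(q,p)=\sm(p-u(t,q))$. Suppose that $\Ent(F_0|\psi_0^{\otimes N})=o(N)$ and $\E U(0)\le o(N)$, as is the case for $F_0=\psi_0^{\otimes N}$. Then
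$$
\sup_{t\le T}\Ent(F_t|\psi_t^{\otimes N})=o(N).
$$
In particular, the empirical measure at time $t$ converges in probability to $\psi_t$.
\end{thm}

\begin{thm}[Collisional relaxation in the mean field scaling]\label{thm:mf}
Let $\lambda=1$, $\gamma=N^{-1-a}$ and $T=N^{1+(1-\kappa)a}$, where $0<a\le a_0$. Let the particles be initially independent with a common density $f_0(p)$, uniform in position, such that $\Ent(f_0|\sm)<\infty$. Then, with $C$ depending only on $\beta$,
$$
\limsup_{N\to\infty}\frac1T\int_0^T\E\Big|\frac1N\sum_i\sA(p_i(t))\Big|\,dt\le C\Ent(f_0|\sm).
$$
\end{thm}

\begin{rem}
Let $f_0$ be Gaussian with temperatures $\beta^{-1}(1+\delta,1,1)$, with $\delta$ small and fixed. The anisotropy starts at order $\delta$, and Theorem \ref{thm:mf} shows that it falls to $O(\delta^2)$. The mean field equation predicts no change, because $\gamma T=N^{-\kappa a}\to0$.
\end{rem}

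\subsection*{Units and conventions}
Until Section \ref{sec:euler} we multiply lengths and times by $L=N^{1/3}$. The torus then has volume $N$, and
$$
U=\G\sum_{i<j}G(q_i-q_j),\qquad G=L^{-1}g(\cdot/L),\qquad \G=\lambda N^{-2/3}\le N^{-1/10}.
$$
The friction becomes $\eps\G^2$. We set
$$
M=\eps^{-\kappa_1},\qquad \rho=\eps^{\kappa},
$$
so that $M$ is the scale $\ell$ in the new units. A quantity is \emph{tame} if it is $O(\eps^{-C})$ for an absolute constant $C$. The letter $\tau_*$ denotes a tame factor that may change from line to line.

Taking $\kappa_1$, then $\kappa$, then $a_0$ small, we can and do assume that
\begin{equation}\label{eq:hier}
M^C\eps^{c}\to0,\qquad \rho^{-C}M^{-c}\to0,\qquad \tau_*\G^{c}\to0
\end{equation}
for the finitely many absolute exponents $C,c>0$ and tame factors that occur below.

The bracket $\langle\cdot\rangle$ denotes the expectation over the process and over uniformly chosen $(t,x)$. Probabilities refer to this law unless stated otherwise. Time is measured from $t$, and we write $f_x$ for $f_{t,x}$ and $q_{ij}=q_i-q_j$, $p_{ij}=p_i-p_j$. Since $T\gg M^2$, shifting $t$ by at most $M^2$ changes probabilities by $o(1)$.

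\section{Collisions: building intuition from the two-body system}\label{sec:two}
The relative motion of an isolated pair solves $\dot q=p$, $\dot p=2\G q/|q|^3$. It conserves the energy, the angular momentum $q\times p=:\G y$, and the Runge--Lenz vector $p\times(q\times p)+2\G q/|q|$. Hence the incoming and outgoing relative velocities $p,p'$ satisfy
\begin{equation}\label{eq:ruth}
|p'|=|p|,\qquad p,p'\perp y,\qquad p'\times y+2p'/|p'|=p\times y-2p/|p| .
\end{equation}
Thus $p'$ is the rotation of $p$ about $y$ by the angle $\theta$ with $\tan(\theta/2)=2/(|y||p|)$.

Let $S(v,v_*,y)=(v',v_*',y)$ be the corresponding map on the two velocities. With $p=v-v_*$ and $\omega=p'/|p'|$, we have $\delta(p\cdot y)\,dy=\mathsf R(|p|,\theta)\,d\omega$. Here $\mathsf R$ is the Rutherford kernel, which is smooth and positive for $p\ne0$ and $0<\theta<\pi$.

Let $\psi(v,v_*,v',v_*')\ge0$ be smooth and compactly supported in this nondegenerate region. Let $\check\psi$ be obtained by exchanging the primed and unprimed variables. Put
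$$
\J_\psi(f)=\iiint\psi\,d\omega\,f(dv)f(dv_*),\qquad \Psi^{\rm in}=\psi/\mathsf R,\qquad \Psi^{\rm out}=\Psi^{\rm in}\circ S^{-1}.
$$
Integrating $\Psi^{\rm in}$ and $\Psi^{\rm out}$ against $\delta(p\cdot y)\,dy\,f(dv)f(dv_*)$ gives $\J_\psi(f)$ and $\J_{\check\psi}(f)$, respectively. We recall a classical fact.

\begin{lem}\label{lem:maxw}
Let $f$ be a finite measure with finite second moment. If $\J_\psi(f)=\J_{\check\psi}(f)$ for all such $\psi$, then $f$ is a Maxwellian.
\end{lem}
\begin{proof}
We may assume that $f$ is a centered probability measure. Under $f\otimes f$, the vector $v-v_*$ is isotropic conditionally on $v+v_*$. Hence the covariance of $f$ is scalar, and $\hat f(\xi+\xi')\hat f(\xi-\xi')$ depends on $\xi'$ only through $|\xi'|$. Comparing $\xi'=\xi$ with $\xi'\perp\xi$ writes $\hat f(\xi)$ as a product of two values of $\hat f$ at radius $|\xi|/\sqrt2$. Iterating, and expanding $\hat f$ to second order at the origin, gives a Gaussian.
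\end{proof}

The strategy for the many-body system is as follows. Fix everything except $p_i$. The values of $p_i$ that lead to a collision about $M$ units of time later form a union of about $M^3$ thin tubes. A density with controlled Fisher information cannot prefer or avoid so many tubes. Incoming pairs are therefore counted by $\J_\psi(f_x)$. The same argument counts the pairs that have just collided by $\J_{\check\psi}(f_x)$. If almost every incoming pair becomes an outgoing one, then $\J_\psi\le\J_{\check\psi}$, which forces detailed balance.

There are two obstacles. First, the other particles displace the pair by more than the collision distance $\G$, so the tubes must be corrected. Second, collisions are far too rare to be controlled by entropy bounds. A few fast particles could, a priori, disturb every one of them. The noise rules this out.

\section{A priori estimates}\label{sec:apriori}
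\subsection{Energy and Fisher information}
Let $\eta$ be a smooth radial probability density supported in $B(0,1/2)$. By Newton's theorem, $G=G*\eta*\eta+G_0-c/N$. Here $G_0\ge0$ is radial, nonincreasing and supported in $B(0,1)$, and $G_0\sim1/|z|$ near $0$. Put
$$
n=\sum_i\eta(\cdot-q_i),\qquad \Phi=G*n,\qquad E=-\G\,\eta*\nabla\Phi .
$$
The force on particle $i$ is $E(q_i)-\G\sum_{j\neq i}\nabla G_0(q_{ij})$, and
\begin{equation}\label{eq:Uplus}
U=U_++O(\G N),\qquad U_+=\G\sum_{i<j}G_0(q_{ij})+\frac{\G}{8\pi}\int|\nabla\Phi|^2\ge0 .
\end{equation}
Dividing space into small cubes shows that $\#\{(i,j):|q_{ij}|\le1\}\lesssim N+U_+/\G$. Also $|z||\nabla G_0|\lesssim G_0+\one_{|z|\le1}$. Therefore
\begin{equation}\label{eq:near}
\G\sum_{i\ne j}|q_{ij}||\nabla G_0(q_{ij})|+\G\int n^2\lesssim U_++\G N,\qquad \int\sup_{B(x,20)}|E|^2dx\lesssim\G U_+ .
\end{equation}

In the original units, $\E H(t)\le\E H(0)+3N\gamma t/\beta$, and
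\begin{equation}\label{eq:diss}
\Ent(F_t|\pi)+\frac\gamma\beta\int_0^t\!\!\int\sum_i|\nabla_{p_i}\log F_s+\beta p_i|^2F_s\,ds\le\Ent(F_0|\pi).
\end{equation}
This standard inequality follows by smoothing $g$ and using lower semicontinuity. Its right side is $O(N)$, by Assumptions \ref{ass} and \eqref{eq:Uplus}. Consequently
\begin{equation}\label{eq:apriori}
\sup_{t\le2T}\E\Big(\sum_i|p_i|^2+U_+\Big)\lesssim N,\qquad \frac1T\int_0^{2T}\sum_i\int|\nabla_{p_i}\sqrt{F_t}|^2\,dt\lesssim \frac N\rho .
\end{equation}
We will use the following consequence of the Sobolev inequality. If $\mathcal B\subset\R^3$ depends on all variables except $p_i$, then
\begin{equation}\label{eq:sob}
\int_{\mathcal B}F\,dp_i\lesssim|\mathcal B|^{2/3}\int|\nabla_{p_i}\sqrt F|^2dp_i .
\end{equation}

\subsection{Close pairs}
\begin{lem}\label{lem:virial}
Let $K\ge1$ and $0<r<1$. Consider the particles $i$ such that $B(q_i,10)$ contains at most $K$ particles and some other particle lies within distance $r$ of $q_i$. Their expected number is $O(NKr^{1/2}/\rho)$.
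\end{lem}
\begin{proof}
Take smooth cutoffs with values in $[0,1]$ as follows. The function $\phi$ equals $1$ on $B(0,2)$ and is supported in $B(0,3)$. The function $\tilde\phi$ equals $1$ on $B(0,3)$ and is supported in $B(0,4)$. The function $\chi$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. With $a_r(z)=(r^2+|z|^2)^{1/2}$, set
$$
\Theta(\mathbf q)=\int\chi\Big(\frac1K\sum_k\tilde\phi(q_k-x)\Big)\sum_{i,j}\phi(q_i-x)\phi(q_j-x)\,a_r(q_{ij})\,dx .
$$
The function $a_r$ is convex and $1$-Lipschitz, and $\nabla^2a_r\gtrsim I/r$ on $B(0,r)$. Where $\chi\ne0$, at most $2K$ particles enter the double sum. Using also $|\nabla\tilde\phi|^2\lesssim\tilde\phi$, we obtain $|\nabla_{q_i}\Theta|\lesssim K$ and
\begin{equation}\label{eq:hess}
\nabla^2\Theta[\xi,\xi]\ge\frac cr\sum{}'\,|\xi_i-\xi_j|^2-CK\sum_i|\xi_i|^2 .
\end{equation}
Here $\sum'$ runs over the pairs with $|q_{ij}|\le r$ for which $B(q_i,10)$ contains at most $K$ particles.

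Move two particles $k,l$ symmetrically about their midpoint. Along this path $\Theta$ is an even function, by permutation symmetry, and it is semiconvex by \eqref{eq:hess}. Hence
$$
q_{kl}\cdot(\nabla_{q_k}-\nabla_{q_l})\Theta\ge-CK|q_{kl}|^2 .
$$
Since $G_0$ is repulsive, \eqref{eq:near} shows that the short range forces contribute at least $-CK(U_++\G N)$ to $\sum_i\dot p_i\cdot\nabla_{q_i}\Theta$. The field $E$ obeys the same bound, by Cauchy--Schwarz and \eqref{eq:near}.

Apply It\^o's formula to $\sum_ip_i\cdot\nabla_{q_i}\Theta$ and average in time. The boundary and friction terms are $O(KN)$, so
$$
\Big\langle\sum{}'\,|p_{ij}|^2\Big\rangle\lesssim rKN .
$$
The particles with a close neighbor at relative speed at least $\delta$ therefore number $O(rKN/\delta^2)$ on average. By \eqref{eq:sob} and \eqref{eq:apriori}, the remaining ones number $O((K\delta^3)^{2/3}N/\rho)$. Take $\delta=r^{1/4}$.
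\end{proof}

\subsection{Free motion in a typical region}
Let $C_0=130$. A path on $[0,M^2]$ is called \emph{$R$-clean} at $x$ if the following hold.

(i) At all times $B(x,R)$ contains at most $R^{C_0}$ particles. Each of them has speed at most $R^{C_0}$, and distance at least $R^{-C_0}$ from every other particle.

(ii) $\int_0^{M^2}\sup_{B(x,R)}|E|\,d\tau\le\G^{2/5}$.

(iii) $|W_k(\tau)-W_k(0)|\le M^2$ for all $k$ and all $\tau\le M^2$.

If $R$ is tame, then on such a path a velocity changes by at most $\G^{1/3}$ during any stay in $B(x,R)$.

\begin{lem}\label{lem:clean}
If $R\ge M^2$ is tame, the path is $R$-clean with probability $1-o(1)$.
\end{lem}
\begin{proof}
Property (iii) follows from Gaussian tails. Put $V=R^6$ and $r=V^{-20}$. Cover $B(x,R)$ by $O(R^3)$ unit balls, and cut $[0,M^2]$ into steps of length at most $1/V$. There are $o(V^2)$ pairs consisting of a ball and a step. For a ball with center $x'$ and a step starting at $\tau_0$, put $B=B(x',20)$ and require:

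(a) the integral over the step of $\sum_{q_k\in B}|p_k|^2$ is at most $V/100$;

(b) at time $\tau_0$, $\sum_{q_k\in B(x',40)}(1+|p_k|^2)\le V^2$;

(c) at time $\tau_0$, $|q_{ij}+sp_{ij}|\ge r$ whenever $0\le s\le1/V$, $q_i\in B$, $q_j\in B(x',30)$ and $j\neq i$;

(d) the integral over the step of $\sup_B|E|$ is at most $V\sqrt\G$.

By Markov's inequality, (a), (b) and (d) each fail with probability $O(V^{-2})$. Suppose that (b) holds and that $i$ violates (c). Then either $i$ has a neighbor within $\sqrt r$, or $p_i$ lies in a union of at most $V^2$ truncated cones of aperture $O(\sqrt r)$, whose total volume is $O(V^5r)$. By Lemma \ref{lem:virial} and \eqref{eq:sob}, this has probability
$$
O\big(\rho^{-1}(V^2r^{1/4}+(V^5r)^{2/3})\big)=O(V^{-2}).
$$
So all the requirements hold simultaneously with probability $1-o(1)$.

The rest is deterministic. Let $m(\tau)=\int_{\tau_0}^\tau\max_{q_k\in B}|p_k|$. By (a), $m\le1/10$ throughout the step. Call a particle \emph{protected} at time $\tau$ if it has stayed in the shrinking ball $B(x',10-10m(\cdot))$ since $\tau_0$. Every particle in $B(x',2)$ is protected. By (b), a protected particle has at most $V^2$ others within distance $1$.

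We claim that protected particles stay at distance at least $r/2$ from all others. As long as this holds, their short range force is $O(\G V^2/r^2)$. By (d), (iii) and \eqref{eq:hier}, they then deviate from straight lines by less than $r/10$. By (c), two protected particles are at least $4r/5$ apart.

Now let $i$ be protected at time $\tau$, and let $j$ have lost protection at time $\tau_j$. Take $\tau_j=\tau_0$ if $j$ was never protected. Put $\mu=m(\tau)-m(\tau_j)$. While in $B$, each of the two particles moves by at most $\mu$ after $\tau_j$, and the ball shrinks by $10\mu$. Hence
$$
|q_{ij}(\tau)|\ge\max(4r/5-2\mu,\,9\mu)\ge3r/5 .
$$
The claim follows by continuity. It gives (i), and (ii) follows by summing (d).
\end{proof}

\subsection{Local homogeneity}
Fix $A\ge1$. Define
$$
\mu_x=M^{-3}\sum_k\delta_{((q_k-x)/M,\;p_k)},\qquad\text{so that}\qquad f_x=\int\zeta(z)\,\mu_x(dz,\cdot).
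$$
Let $\|\cdot\|$ be the norm dual to the $C^{10}$ functions supported in $\{|z|\le100A,\ |v|\le10A\}$, and put
$$
\mathfrak d=\|\mu_x-dz\otimes f_x\| .
$$
Changing the coordinates of one particle changes $\mathfrak d$ by $O(M^{-3})$.

\begin{lem}\label{lem:hom}
With probability $1-o(1)$, $\mathfrak d\le M^{-1/4}$.
\end{lem}
\begin{proof}
For a test function $w$ we have $(\mu_x-dz\otimes f_x)(w)=\mu_x(w-\zeta\int w\,dz)$. The last function has zero integral in $z$. It is therefore the $z$-divergence of a compactly supported field with bounded $C^{10}$ norm. Expanding that field in a Fourier series gives
$$
\mathfrak d\lesssim\sum_{\xi\in\mathbf Z^6}(1+|\xi|)^{-10}|\mu_x(\nabla_zY_\xi)| ,
$$
where $Y_\xi$ is a fixed cutoff times a Fourier mode.

It suffices to bound $\mathfrak d$ at time $M^2$. Let $Y$ be the real or imaginary part of some $Y_\xi$, normalized so that $\|Y\|_{C^2}\le1$. Let $\partial_z$ be a coordinate derivative, and $\partial_v,\partial_{p_k}$ the corresponding velocity derivatives. On an $M^3$-clean path, the value of $\mu_x(\partial_zY)$ at time $M^2$ equals $\Sigma+O(\tau_*\G^{1/3})$, where
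$$
\Sigma=M^{-3}\sum_k(\partial_zY)_k=M^{-4}\sum_k\big(\partial_{p_k}Y_k-(\partial_vY)_k\big).
$$
The subscript $k$ means evaluation at $((q_k+M^2p_k-x)/M,p_k)$, using the data at time $0$.

Let $\vartheta(\Sigma)=\Sigma/(\Sigma^2+M^{-2})^{1/2}$. Then $|\Sigma|\le\Sigma\vartheta(\Sigma)+1/M$ and $|\partial_{p_k}\vartheta(\Sigma)|\lesssim1/M$. Integrate by parts in each $p_k$, average in $x$, and use \eqref{eq:apriori}. This gives $\langle|\Sigma|\rangle\lesssim\rho^{-1/2}/M$. The sum over $\xi$ converges because $\|Y_\xi\|_{C^2}\lesssim(1+|\xi|)^2$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Good paths}
Set
$$
R_1=M^{2C_0+2},\qquad R_2=1/\eps,\qquad R_3=R_2^{C_0+1},\qquad R_4=R_3^2,
$$
and $d_k=R_2+|q_k-x|$. A path is \emph{good} at $x$ if it is clean at the radii $M^2,R_1,R_2,R_4$, if $\mathfrak d\le M^{-1/4}$ at the times $0$ and $3M$, and if
\begin{equation}\label{eq:far}
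\int_0^{3M}\sum_k\big(d_k^{-3}+R_2(1+|p_k|)\,d_k^{-4}\big)\,d\tau\le M^2 .
\end{equation}
The left side of \eqref{eq:far} has mean $O(M\log N)$. Hence the path is good with probability $1-o(1)$.

On a good path, $\sum_kd_k^{-3}\lesssim M$ at all times in $[0,3M]$, because \eqref{eq:far} bounds both the mean and the variation of this sum. Moreover, for smooth $\phi$ supported in $B(0,10A)$,
\begin{equation}\label{eq:const}
f_x(\phi)\big|_{3M}=\mu_x\big(\zeta(z+3v)\phi(v)\big)\big|_0+o(1)=f_x(\phi)\big|_0+o(1).
\end{equation}

\section{Counting collisions: general case}\label{sec:count}
Fix $\psi$ as in Section \ref{sec:two}. Choose $A$ so that $|v|,|v_*|,|y|\le A$ and $|v-v_*|,|y|\ge1/A$ on the supports of $\Psi^{\rm in}$ and $\Psi^{\rm out}$.

Fix also $A'$, and a cutoff $\chi$ equal to $1$ on $B(0,5A)$ and supported in $B(0,10A)$. Let $\mathcal G$ be the set of states with $\mathfrak d\le2M^{-1/4}$ and $f_x(\chi)\le A'$. Define $\mathcal G'$ in the same way, with the bounds $3M^{-1/4}$ and $A'+1$. Constants may depend on $\psi$ and $A'$.

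\subsection{Predicting a collision}
For an ordered pair $(i,j)$, write
$$
q=q_{ij},\qquad p=p_{ij},\qquad s=-|q|^2/(q\cdot p).
$$
Then $-q/s$ is the component of $p$ along $q$. Define the straight lines
$$
\bar q_k(\tau)=q_k+\tau p_k\quad(k\ne i),\qquad \bar q_i(\tau)=\bar q_j(\tau)+(1-\tau/s)\,q .
$$
The lines of $i$ and $j$ meet at time $s$.

Split $-\nabla G=\sK_1+\sK_2$ by a smooth cutoff, so that $\sK_1$ is supported in $B(0,R_2/2)$ and $|\nabla^m\sK_2(z)|\lesssim(R_2+|z|)^{-2-m}$. Let $\mathcal N$ be the set of $k\ne i,j$ with $|q_k-x|\le R_3$ and $|p_k|\le R_3/M$. The predicted torque of the other particles on the pair is
$$
D=\G\int_0^s\bar q_{ij}\times\Big[\sum_{k\in\mathcal N}\big(\sK_1(\bar q_{ik})-\sK_1(\bar q_{jk})\big)+\sum_{k\ne i,j}\nabla\sK_2(x-q_k)\,\bar q_{ij}\Big]d\tau .
$$
We set
$$
y=(q\times p+D)/\G .
$$
The vector $D$ is orthogonal to $q$, and it depends on $p_i$ only through $s$. Hence $(s,y)$, with $y\perp q$, are coordinates for $p_i$, and
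\begin{equation}\label{eq:jac}
dp_i=\frac{\G^2\,dy\,ds}{|q|\,s^2}.
\end{equation}

Fix a smooth probability density $\zeta_0$ supported in $(1,2)$. Put $\zeta^{\rm in}(s)=\zeta_0(s/M)$ and $\zeta^{\rm out}(s)=\zeta_0(3+s/M)$. For $\bullet\in\{{\rm in},{\rm out}\}$, let
$$
\Xi^\bullet_{ij}(s,y)=\zeta\Big(\frac{q_j+sp_j-x}M\Big)\zeta^\bullet(s)\,\Psi^\bullet(p_j-q/s,p_j,y),\qquad X_{ij}^\bullet=\Xi^\bullet_{ij}\,\one_{|D|\le\G^{1/2}} .
$$
Thus $X^{\rm in}$ counts pairs about to collide near $x$, and $X^{\rm out}$ counts pairs that appear to have just collided there. On their supports $|q|\asymp M$, and $p+q/s=O(\G^{1/2})$.

\subsection{The number of incoming and outgoing pairs}
Let $\phi_\rho$ be an even mollifier supported in $B(0,\rho)$. For weights $w_{ij}\in[0,1]$ depending on the state and on $x$, define
$$
Y^\bullet_{ij}[w]=\iint\phi_\rho(p+q/s)\,\Xi^\bullet_{ij}(s,y)\,\tilde w_{ij}(s,y)\,\frac{\G^2\,dy\,ds}{|q|\,s^2}.
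$$
In this formula $s$ and $y$ are integration variables. The factor $\tilde w_{ij}(s,y)$ is the value of $w_{ij}\one_{|D|\le\G^{1/2}}$ when $p_i$ is replaced by the velocity with coordinates $(s,y)$. Let $Y^\bullet_{ij}$ be the same integral with $\tilde w=1$. Put $\J^{\rm in}=\J_\psi$ and $\J^{\rm out}=\J_{\check\psi}$.

\begin{lem}\label{lem:count}
On $\mathcal G'$,
\begin{equation}\label{eq:main}
\sum_jY^\bullet_{ij}\lesssim\G^2M,\qquad\sum_{i,j}Y^\bullet_{ij}=\G^2M^4\big(\J^\bullet(f_x)+o(1)\big).
\end{equation}
If the weights vanish outside $\mathcal G$, then
\begin{equation}\label{eq:smooth}
\Big\langle\sum_{i,j}X^\bullet_{ij}w_{ij}\Big\rangle=\Big\langle\sum_{i,j}Y^\bullet_{ij}[w]\Big\rangle+o(\G^2M^4).
\end{equation}
The same holds if $t$ is shifted by $3M$.
\end{lem}
\begin{proof}
We omit $\bullet$. The sum $\sum_jY_{ij}$ is $\G^2M$ times the integral against $\mu_x$ of a function of $((q_j-x)/M,p_j)$ whose $C^{10}$ norm is $O(\rho^{-13})$. By \eqref{eq:hier} we may replace $\mu_x$ by $dz\otimes f_x$.

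Change variables from $q_j$ to $-q/s$; the Jacobian is $|s|^3$. With $\bar\Psi=\int\Psi\,\delta(p\cdot y)\,dy$, this gives
$$
\sum_jY_{ij}=\G^2\iint\zeta^\bullet(s)\,\zeta\Big(\frac{q_i+sp_i-x}M\Big)\bar\Psi(p_i,v_*)\,ds\,f_x(dv_*)+o(\G^2M).
$$
Only $O(M^3)$ indices $i$ contribute. Summing over them, and replacing $\mu_x$ by $dz\otimes f_x$ once more, proves \eqref{eq:main}.

For \eqref{eq:smooth}, fix $i$ and all variables except $p_i$. Consider the measure $\sigma_i=\sum_jX_{ij}w_{ij}\,dp_i$. If it is nonzero, the state lies in $\mathcal G'$ for every value of $p_i$. We claim that
\begin{equation}\label{eq:kato}
\sup_v\int_{|v-v'|\le2\rho}\frac{\sigma_i(dv')}{|v-v'|}\lesssim\mathcal K:=\G^2M\rho^2\log N .
\end{equation}
By \eqref{eq:jac}, a single $j$ gives a ball of radius $d$ a mass $O(\min(d^3,\G^2M^{-2}d))$. So it contributes $O(\G^2M^{-2}\log N)$. For $j$ to contribute at all, $q_j$ must lie within $O(\rho M)$ of a segment of length $O(M)$ determined by $q_i$ and $v-p_j$. Since $\mathfrak d\le3M^{-1/4}$, testing $\mu_x$ against a smooth majorant of this condition shows that there are $O(\rho^2M^3)$ such $j$. This proves \eqref{eq:kato}.

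We next show that every $h\in H^1(\R^3)$ satisfies
\begin{equation}\label{eq:trace}
\iint|h(v)-h(v+\xi)|^2\phi_\rho(\xi)\,d\xi\,\sigma_i(dv)\lesssim\mathcal K\int|\nabla h|^2 .
\end{equation}
The difference between $h(v)$ and the mean of $h$ on $B(v,\rho)$ is at most a constant times
$$
\mathcal I|\nabla h|(v):=\int_{B(v,\rho)}|\nabla h(v')|\,|v-v'|^{-2}dv' .
$$
View $\mathcal I$ as an operator from $L^2(dv)$ to $L^2(\sigma_i)$. The kernel of $\mathcal I\mathcal I^*$ is $O(|v-v'|^{-1}\one_{|v-v'|\le2\rho})$, so Schur's test and \eqref{eq:kato} give $\|\mathcal I\|^2\lesssim\mathcal K$. By Poincar\'e's inequality, the variance of $h$ on $B(v,\rho)$ is $O(\rho^{-1}\int_{B(v,\rho)}|\nabla h|^2)$. This term is handled by $\rho^{-1}\sigma_i(B(v,\rho))\lesssim\mathcal K$, and \eqref{eq:trace} follows.

Apply \eqref{eq:trace} to $h=\sqrt{F_t}$. Integrate over the other variables, sum over $i$, and average over $t$ and $x$. Since $\sigma_i=0$ unless $|q_i-x|\lesssim M$, the bound \eqref{eq:apriori} and the triangle inequality in $L^2$ give
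$$
\Big|\Big\langle\sum_{i,j}X_{ij}w_{ij}\Big\rangle^{1/2}-\Big\langle\sum_i(\sigma_i*\phi_\rho)(p_i)\Big\rangle^{1/2}\Big|^2\lesssim\frac{\mathcal KM^3}\rho=o(\G^2M^4).
$$
Finally, by \eqref{eq:jac}, $\sum_i\sigma_i*\phi_\rho$ differs from $\sum_{i,j}Y_{ij}[w]$ only by a shift of size $O(\G^{1/2})$ inside $\phi_\rho$. The resulting error is $O(\tau_*\G^{5/2})$. Together with \eqref{eq:main}, this proves \eqref{eq:smooth}.
\end{proof}

\subsection{Incoming pairs become outgoing pairs}
Given a state, replace $p_i$ by $p_i'$ and consider the probability that the path started from the new state is not good at $x$. Let $\varpi_i$ be the essential infimum of this probability over $|p_i'|\le2A$. It does not depend on $p_i$. By \eqref{eq:main}, and because paths are good with probability $1-o(1)$,
\begin{equation}\label{eq:varpi}
\Big\langle\one_{\mathcal G'}\sum_{i,j}\varpi_i\,Y^{\rm in}_{ij}\Big\rangle=o(\G^2M^4).
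\end{equation}

To $(s,y)$ in the support of $\Xi_{ij}^{\rm in}$ we attach two \emph{broken lines}. They follow $\bar q_i$ and $\bar q_j$ until time $s$, and then continue until time $3M$ with the velocities given by $S(p_j-q/s,p_j,y)$. Call the pair \emph{separated} if, at all times, both broken lines are at distance at least $\eps^{1/4}$ from $\bar q_k$, for every $k\ne i,j$ with $|q_k-x|\le R_1$ and $|p_k|\le R_1$.

On a good path, every particle that enters $B(x,M^2)$ initially satisfies these two bounds. So if $\varpi_i<1$ and the pair is separated, the broken lines avoid the lines of all $k\in\mathcal N$. In that case $|D|\le\tau_*\G\le\G^{1/2}$.

\begin{lem}\label{lem:sep}
The parameters $(s,y)$ for which $\varpi_i<1$ and the pair is not separated contribute $o(\G^2M^4)$ to $\langle\sum_{i,j}Y_{ij}^{\rm in}\rangle$.
\end{lem}
\begin{proof}
If $\varpi_i<1$, then $B(x,R_1)$ contains at most $M^C$ particles, and every other particle is at distance at least $M^{-C}$ from $q_i$ and $q_j$. Fix $(s,y)$. If particle $k$ violates the separation, it does so at a time $\tau\ge M^{-C}$. Then $p_k$ lies within $M^C\eps^{1/4}$ of two curves of length at most $M^C$, which do not depend on $p_k$. This set has volume at most $M^C\eps^{1/2}$. Using $\phi_\rho\lesssim\rho^{-3}$, \eqref{eq:sob} and \eqref{eq:apriori}, the contribution is $O(\G^2M^C\rho^{-4}\eps^{1/3})$.
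\end{proof}

\begin{prop}\label{prop:coupling}
Start the dynamics from a state in which $X^{\rm in}_{ij}>0$, the pair $(i,j)$ is separated, and $\varpi_i<1$. With probability at least $1-\varpi_i-O(\eps^{1/2})$, the following hold at time $3M$:
\begin{itemize}
\item $X^{\rm out}_{ij}$ equals the initial value of $X^{\rm in}_{ij}$, up to $o(1)$;
\item $\mathfrak d\le2M^{-1/4}$;
\item the relation \eqref{eq:const} holds between the initial and final values of $f_x$.
\end{itemize}
The errors are uniform over such states.
\end{prop}
\begin{proof}
\emph{Step 1: a coupling.} Choose $|p_i'|\le2A$ so that the \emph{reference} path, started with $p_i'$ in place of $p_i$, is good with probability at least $1-\varpi_i-\eps$. Call the particles of $\mathcal N\cup\{i,j\}$ \emph{inner} and the others \emph{outer}.

We define a second process, started from the given state and driven by the same Brownian motions. Its inner particles obey \eqref{eq:LG}. Its outer particles receive the extra drifts $\delta_k$ that make them follow their reference paths exactly. These drifts are switched off if the cost
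$$
\frac1{\eps\G^2}\int\sum_k|\delta_k|^2\,d\tau
$$
reaches $\eps$. By Girsanov's theorem and Pinsker's inequality, the law of the second process is within $O(\eps^{1/2})$ of the true law in total variation. It therefore suffices to prove the conclusions for the second process, on the event that the reference path is good.

On this event, the inner reference particles stay in $B(x,5R_3)$. No outer particle enters $B(x,R_2)$. Indeed, its speed there would be at most $R_2^{C_0}$, and following it backwards inside $B(x,R_4)$ would show that it belongs to $\mathcal N$.

We argue by continuity on $[0,3M]$. Assume that, so far, the drifts have not been switched off, that $i$ and $j$ are within $\eps^{1/4}/4$ of their broken lines, and that the particles of $\mathcal N$ are within $\G^{1/2}$ of their reference positions. We improve each of these assumptions.

\emph{Step 2: the other particles.} Counts and inverse distances in $B(x,R_4)$ are tame, and $\sum_k d_k^{-3}\lesssim M$. So the force on a particle of $\mathcal N$ differs from its reference value by at most $\tau_*\G$. Its position and velocity therefore differ from the reference ones by at most $\tau_*\G$.

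In both processes, $i$ and $j$ stay within $O(M)$ of $x$. Hence, for outer $k$,
$$
|\delta_k|\lesssim(\G M+\tau_*\G^2)\,d_k^{-3}.
$$
By \eqref{eq:far}, the cost is $O(M^4\eps^{-1}R_2^{-3})=O(M^4\eps^2)$, which is less than $\eps$. This improves the first and third assumptions. It also shows that $\mu_x$ differs from its reference value by $O(M^{-3})$ in norm. Once the continuity argument is closed, this gives the last two conclusions.

\emph{Step 3: the approach.} The forces of the other particles on $i$ and on $j$ have time integrals $O(\G^{2/5})$. From now on $q$ and $p$ denote the relative position and velocity at the current time. Let $w$ be the accumulated contribution of friction and noise to $p$, and put $v=p-w$. Then
$$
\dot q=v+w,\qquad\dot v=2\G q/|q|^3+h,\qquad|w|\lesssim\G\eps^{1/2}M^2,\qquad|h|\le\tau_*\G|q| .
$$
Here $h$ is the difference of the forces exerted by the other particles, plus a periodic correction of size $O(\G|q|/N)$. The vector $J=q\times v$ satisfies
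\begin{equation}\label{eq:J}
\dot J=w\times v+q\times h .
\end{equation}

Let $t_-=s-\G^{1/4}$. Until $t_-$ the mutual impulse is $O(\G^{3/4})$, so $i$ and $j$ stay within $O(M\G^{1/3})$ of their lines. We compare $\int_0^{t_-}q\times h$ with $D$.

Only particles of $\mathcal N$ contribute through $\sK_1$. Replacing all trajectories by their lines, and $t_-$ by $s$, costs at most $\tau_*\G^{5/4}$. In the $\sK_2$ part, we linearize at $x$ and freeze the $q_k$ at their initial positions. By the bound on $\nabla^2\sK_2$ and \eqref{eq:far}, this costs $O(\G M^5/R_2)$. Thus \eqref{eq:J} gives
\begin{equation}\label{eq:Jminus}
J(t_-)/\G=y+O(M^3\eps^{1/2}).
\end{equation}

\emph{Step 4: the collision.} Let
$$
e=\frac{|v|^2}2+\frac{2\G}{|q|},\qquad\mathsf r=v\times J+\frac{2\G q}{|q|}.
$$
While $e\asymp1$, we have $|q|\gtrsim\G$ and $|v|\lesssim1$. Direct differentiation then shows that $e$, $J/\G$ and $\mathsf r/\G$ have tame derivatives. Moreover,
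$$
\frac{d}{d\tau}(q\cdot v)=|v|^2+\frac{2\G}{|q|}+o(1)\gtrsim1 .
$$
Hence $|q|$ returns to the value $|q(t_-)|\asymp\G^{1/4}$ at a time $t_+=t_-+O(\G^{1/4})$. In between, $e$, $J/\G$ and $\mathsf r/\G$ change by at most $\tau_*\G^{1/4}$.

Since $J=O(\G)$, we have $q/|q|=\pm v/|v|+O(\G^{3/4})$ at the times $t_\pm$. So \eqref{eq:ruth} holds up to small errors. The center of mass velocity changes by $O(\G^{1/3})$. By \eqref{eq:Jminus}, the outgoing velocities equal those of the broken lines up to $O(M^3\eps^{1/2})$.

After $t_+$ the velocities change by $O(\G^{1/3})$. The pair therefore stays within $O(M^4\eps^{1/2})\ll\eps^{1/4}$ of the broken lines. This closes the continuity argument.

\emph{Step 5: the final state.} Compute $s$, $D$ and $y$ from the state at time $3M$. The new value of $s$ is the old one minus $3M$, up to $\tau_*\G^{1/4}$. The new set $\mathcal N$ again contains every other particle that entered $B(x,R_2)$, and its members have stayed in $B(x,R_4)$. So Step 3 applies backwards in time on $[t_+,3M]$. It shows that the new $D$ is at most $\tau_*\G$, and that the new $y$ equals $J(t_+)/\G+O(M^3\eps^{1/2})$.

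The two predicted collision points differ by $o(1)$. Since $\Psi^{\rm out}=\Psi^{\rm in}\circ S^{-1}$, the first conclusion follows.
\end{proof}

\section{Proof of main results}\label{sec:proof}
\subsection{Proof of Theorem \ref{thm:le}}
Let $\chi_1$ be a Lipschitz cutoff equal to $1$ on $[0,A'-1]$ and to $0$ on $[A',\infty)$. Define
$$
\Lambda=\chi_1(f_x(\chi))\,\min\big(1,(\J_\psi(f_x)-\J_{\check\psi}(f_x))_+\big).
$$
It changes by $o(1)$ when one velocity is modified, and also under \eqref{eq:const}. Take the weights
$$
w_{ij}=\Lambda\,\one_{\mathcal G}\,(1-\varpi_i)\,\one_{\{(i,j)\text{ separated}\}} .
$$
When $w_{ij}>0$, the condition $|D|\le\G^{1/2}$ holds automatically. Lemmas \ref{lem:hom}, \ref{lem:count} and \ref{lem:sep}, together with \eqref{eq:varpi}, give
$$
\Big\langle\sum_{i,j}X^{\rm in}_{ij}w_{ij}\Big\rangle\ge\G^2M^4\big(\langle\Lambda\J_\psi(f_x)\rangle-o(1)\big).
$$
Apply Proposition \ref{prop:coupling} and the Markov property to each pair. This gives
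$$
\Big\langle\sum_{i,j}X^{\rm in}_{ij}w_{ij}\Big\rangle\le\Big\langle\sum_{i,j}\big(X^{\rm out}_{ij}\Lambda\one_{\mathcal G}\big)\big|_{3M}\Big\rangle+o(\G^2M^4).
$$
The additive errors are incurred only by pairs with $X_{ij}^{\rm in}w_{ij}>0$. Their expected number is $O(\G^2M^4)$, by Lemma \ref{lem:count} with slightly larger cutoffs.

By Lemma \ref{lem:count} again, the right side is at most $\G^2M^4(\langle\Lambda\J_{\check\psi}(f_x)\rangle+o(1))$. Hence
$$
\big\langle\Lambda\,(\J_\psi(f_x)-\J_{\check\psi}(f_x))\big\rangle\le o(1).
$$
Since $A'$ is arbitrary and $\langle f_x(\R^3)\rangle=1$, the quantity $(\J_\psi-\J_{\check\psi})_+$ tends to zero in probability. Exchanging $\psi$ and $\check\psi$ gives the same for the negative part.

The functionals $\J_\psi$ are vaguely continuous, and every limit of $f_x$ has finite second moment almost surely, by \eqref{eq:apriori}. Lemma \ref{lem:maxw}, applied with a countable dense family of functions $\psi$, shows that every limit is Maxwellian. The statement on the mass is proved after Lemma \ref{lem:ent}. \qed

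\subsection{The pressure tensor}\label{sec:euler}
We return to the original units. Let $u(t,q)$ be bounded and Lipschitz, uniformly in $N$. Put
$$
\psi_t=\sm(p-u(t,q)),\qquad v_k=p_k-u(t,q_k),\qquad h(t)=N^{-1}\Ent(F_t|\psi_t^{\otimes N}).
$$
For a function $\phi$ with $|\phi(v)|\lesssim1+|v|^2$, define
$$
S_\phi(t,x)=\frac1{N\ell^3}\sum_k\zeta\Big(\frac{q_k-x}\ell\Big)\phi(v_k)-\int\phi\,\sm ,
$$
and write $Q(s)=\min(|s|^2,|s|)$.

\begin{lem}\label{lem:ent}
Uniformly in $t$, we have $\int\E\,Q(S_\phi)\,dx\lesssim h+o(1)$. Moreover,
$$
\frac1N\,\E\sum_k(1+|v_k|^2)\one_{|v_k|>A}\le Ch+\delta_A ,
$$
where $C$ does not depend on $A$, and $\delta_A\to0$ as $A\to\infty$.
\end{lem}
\begin{proof}
The second bound follows directly from the entropy inequality.

For the first, $\psi_t^{\otimes N}$ is a Poisson process of intensity $N\psi_t$, conditioned on an event of probability at least $cN^{-1/2}$. Take a grid of $n_*\asymp\ell^{-3}$ points with spacing at least $2\ell$. Under the Poisson law, the values of $S_\phi$ at these points are independent. Bernstein's inequality gives $\E\exp(cN\ell^3Q(S_\phi))\le C$. By the entropy inequality,
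$$
cN\ell^3\sum_{x\in\text{grid}}\E\,Q(S_\phi(x))\le Nh+Cn_*+C\log N .
$$
Average over translations of the grid, and use $N\ell^3=M^3\to\infty$.
\end{proof}

For $u=0$, \eqref{eq:diss} and \eqref{eq:Uplus} give $h=O(1)$. The same argument, with the Poisson tail in place of Bernstein's inequality, bounds $\langle\mathfrak m\log_+\mathfrak m\rangle$, where $\mathfrak m=f_{t,x}(\R^3)$. The mass is thus uniformly integrable. By \eqref{eq:apriori}, none of it escapes to infinite velocity. So every limit in Theorem \ref{thm:le} has expected mass one.

\begin{prop}\label{prop:stress}
Under Assumptions \ref{ass}, the traceless pressure $\Pi=S_{\sA}$ satisfies
$$
\int\E|\Pi(t,x)|\,dx\le Ch(t)+e_N(t),\qquad\frac1T\int_0^Te_N\,dt\to0,
$$
where $C$ depends only on $\beta$ and the fixed function $\zeta$.
\end{prop}
\begin{proof}
Let $\chi_A$ be continuous and compactly supported, with values in $[0,1]$, and equal to $1$ on $[0,2A^2]$. The functional
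$$
f\mapsto\iint\chi_A(|p|^2+|p_*|^2)\,\sA(p-p_*)\,f(dp)f(dp_*)
$$
is vaguely continuous and vanishes on Maxwellians. It is bounded on $\{\mathfrak m\le2\}$. By Theorem \ref{thm:le}, its value at $f_{t,x}$ tends to zero in mean on that event.

On the same event, removing $\chi_A$ costs at most $C\int_{|p|>A}|p|^2f_{t,x}(dp)$. For large $A$, Lemma \ref{lem:ent} bounds the mean of this cost by $Ch+C\delta_{A/2}$.

Without $\chi_A$, the functional equals $2(\mathfrak m\Pi-\sA(S_v))$, up to an error of mean $O(\ell)$ caused by the variation of $u$. On $\{\mathfrak m\le2\}$ we have $|S_v|^2\le2S_{|v|^2}+6/\beta$. Therefore
$$
|\Pi|\lesssim|\mathfrak m\Pi-\sA(S_v)|+Q(S_1)+Q(\Pi)+Q(S_v)+Q(S_{|v|^2}).
$$
On $\{\mathfrak m>2\}$ we have $S_1>1$, so $|\Pi|\le Q(S_1)+Q(\Pi)$. Apply Lemma \ref{lem:ent}, and let $A\to\infty$ slowly with $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mf}}
Assumptions \ref{ass} hold, with $\eps=N^{-a}$. Take $u=0$. By \eqref{eq:diss}, $Nh(t)+\beta\E U(t)$ is at most its initial value, which is $N\Ent(f_0|\sm)$ because $\int g=0$. By \eqref{eq:Uplus}, it follows that $h(t)\le\Ent(f_0|\sm)+o(1)$. Since $\int\Pi\,dx=N^{-1}\sum_i\sA(p_i)$, Proposition \ref{prop:stress} gives the result. \qed

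\subsection{Proof of Theorem \ref{thm:euler}}
Assumptions \ref{ass} hold, with $\eps=\gamma_0N^{-2\alpha-b}$. Let
$$
\mathcal F(t)=h(t)+\beta N^{-1}\E U_+(t),
$$
so that $\mathcal F(0)=o(1)$. Up to a constant and an error $O(\G N)$,
$$
N\mathcal F=\Ent(F_t|\pi)+\beta\,\E\sum_i\Big(\frac{|u|^2}2-p_i\cdot u\Big)(t,q_i).
$$
Use \eqref{eq:diss} for the first term, and It\^o's formula with the Euler equation for the second. The dissipation and friction terms combine into
$$
-\frac\gamma\beta\int\sum_i|\nabla_{p_i}\log F+\beta v_i|^2F\le0,
$$
up to an error $O(N|\gamma-\gamma_\infty|)$. We obtain
\begin{equation}\label{eq:gron}
\mathcal F(t)\le o(1)+\frac\beta N\int_0^t\E\sum_i\Big(-\nabla u:\sA(v_i)+v_i\cdot\nabla P+u\cdot\nabla_{q_i}U\Big)ds,
\end{equation}
where $u$, $\nabla u$ and $\nabla P$ are evaluated at $(s,q_i)$. We bound the three terms in turn.

The first term equals $-N\int\nabla u:\Pi\,dx$, up to an error of mean $O(\ell N)$. By Proposition \ref{prop:stress}, it contributes at most $C\int_0^th+o(1)$.

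For the second term, normalize $\int P=0$ and write
$$
\sum_iv_i\cdot\nabla P=\frac d{ds}\sum_iP(s,q_i)-\sum_i(\partial_sP+u\cdot\nabla P)(s,q_i).
$$
Both $P$ and $\partial_sP+u\cdot\nabla P$ have mean zero. For a smooth function $\phi$ of mean zero, the identity $n=1-\Delta\Phi/4\pi$ and \eqref{eq:apriori} give
$$
\E\Big|\frac1N\sum_i\phi(q_i)\Big|\lesssim L^{-1}+(\G L^2)^{-1/2}=L^{-1}+\lambda^{-1/2}.
$$
So the second term contributes $o(1)$.

For the third term we use microscopic lengths, in which $u$ has Lipschitz constant $O(1/L)$. By symmetrization and \eqref{eq:near}, the short range forces contribute $O(L^{-1}(U_++\G N))$. The long range part is
$$
-\sum_iu(q_i)\cdot E(q_i)=\G\int\nabla\Phi\cdot\eta*\Big(u\sum_i\delta_{q_i}\Big)=\G\int n\,u\cdot\nabla\Phi+O\Big(\frac\G L\int n|\nabla\Phi|\Big).
$$
Since $\nabla\cdot u=0$, we have $\int n\,u\cdot\nabla\Phi=\frac1{4\pi}\int\nabla u:\nabla\Phi\otimes\nabla\Phi$. By \eqref{eq:Uplus} and \eqref{eq:near}, both terms are again $O(L^{-1}(U_++\G N))$. Returning to the original units multiplies by $L$, so
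$$
\Big|\sum_iu\cdot\nabla_{q_i}U\Big|\lesssim U_++\G N .
$$

Thus \eqref{eq:gron} becomes $\mathcal F(t)\le o(1)+C\int_0^t\mathcal F$, and Gr\"onwall's inequality gives $\sup_{t\le T}\mathcal F=o(1)$. Convergence of the empirical measure follows from the entropy inequality and exponential concentration under $\psi_t^{\otimes N}$. \qed

\section{Extension and outlook}\label{sec:ext}
The results have three limitations.

First, they need some noise. The lower bound $\eps\ge N^{-a_0}$ comes from Proposition \ref{prop:coupling}: a weaker noise hides the pair only beyond a larger radius, and Lemma \ref{lem:clean} must reach that radius. We have not optimized $a_0$, and the case $\gamma=0$ is open.

Second, Theorem \ref{thm:le} is local in space. In the mean field scaling we do not prove that the local Maxwellians merge into a global one. This is why the bound in Theorem \ref{thm:mf} is quadratic in the initial perturbation, rather than zero.

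Third, the proof uses only collisions with a deflection of order one, and it identifies the equilibria of the collision process rather than its evolution. Grazing collisions should shorten the relaxation time to $N/(\lambda^2\log N)$. Deriving the Landau equation on that time scale from \eqref{eq:LG} remains open.

\end{document}
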